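# The geodesic metric on simple CLE carpets: exact normalization, unique geodesics, and the distance exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $8/3<\kappa<4$, Miller and Tian constructed the geodesic metric on the $\mathrm{CLE}_\kappa$ carpet as a subsequential limit in probability of Minkowski first passage percolation, with an implicit normalization. We prove that the convergence holds almost surely, without subsequences, and with the pure power normalization $\varepsilon^{2-\theta}$. We then prove three conjectures from their paper. Typical points are joined by a unique geodesic. Their distance has no atoms. The exponent $\theta(\kappa)$ is continuous, strictly increasing, and tends to $1$ as $\kappa\downarrow8/3$.

## 1. Introduction

Fix $\kappa\in(8/3,4)$ and let $\Gamma$ be a whole-plane nested $\mathrm{CLE}_\kappa$. For $L\in\Gamma$, the carpet $X(L)$ consists of the points on or inside $L$ that are not strictly inside a loop nested in $L$. Let $|A|_\varepsilon$ be the area of the $\varepsilon$-neighbourhood $B_\varepsilon(A)$. Minkowski first passage percolation on a compact set $X$ is
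$$D_X^\varepsilon(x,y)=\inf\{|P|_\varepsilon: P\text{ a path in }X\text{ from }x\text{ to }y\}.$$

**Known results.** Miller [M] proved tightness of these distances after division by a median. Miller and Tian [MT] proved, for a median $\mathfrak a_\varepsilon$, that $\mathfrak a_\varepsilon^{-1}D_X^\varepsilon$ converges in probability along subsequences. The limit is a geodesic metric, characterized up to a constant by a list of axioms. It scales with a unique exponent $\theta=\theta(\kappa)\in(1,2)$. This gives $\mathfrak a_\varepsilon=\varepsilon^{2-\theta+o(1)}$, but allows an unbounded correction to the power.

The paper [MT] also quotes Hughes's bound $\theta<1+\kappa/8$, and announces work on confluence and on covariance under a deterministic conformal map. More recently, Miller and Yuan [MY] proved almost sure convergence with pure power normalization for the *volume measure* of the carpet. I know of no such result for the metric, and of no proof of the conjectures settled below.

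**Theorem A.** A deterministic multiple $D$ of the Miller–Tian metric has the following properties, almost surely, for every carpet $X=X(L)$.

1. As $\varepsilon\to0$,
$$\sup_{x,y\in X}\big|\varepsilon^{\theta-2}D_X^\varepsilon(x,y)-D_X(x,y)\big|\to0 .$$
2. Simultaneously for all conformal maps $\phi$ defined near $X$, and uniformly in $x,y$,
$$\varepsilon^{\theta-2}D^\varepsilon_{\phi(X)}(\phi(x),\phi(y))\to\inf_{P:x\to y}\int_P|\phi'|^\theta\,d\mathrm{len}_{D_X}.$$

In particular $\mathfrak a_\varepsilon\asymp\varepsilon^{2-\theta}$.

Let $\mu_X$ be the conformally covariant measure on the carpet [MS].

**Theorem B.** Almost surely, for every $X=X(L)$ and $\mu_X\otimes\mu_X$-almost every $(x,y)$, there is exactly one geodesic from $x$ to $y$. If $N\subset[0,\infty)$ is a deterministic Lebesgue null set, then almost surely $D_X(x,y)\notin N$ for almost every pair.

**Theorem C.** The function $\theta$ is continuous and strictly increasing on $(8/3,4)$, and $\theta(\kappa)\to1$ as $\kappa\downarrow8/3$.

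Theorem A strengthens the convergence theorem of [MT]. Theorems B and C prove the first three conjectures of [MT, §1.6]. We use the main theorems of [MT] as input, and we do not treat $\kappa=4$.

**Method.** The main tool is a Peierls estimate that holds along every path in the carpet, including paths that follow large loops. It lets us compare $D^\varepsilon$ with $D$ in boxes of size $\varepsilon/\delta$ with $\delta$ fixed, so that errors do not accumulate over scales.

The principle that exact scaling of a limit forces a pure power appears in [MY]. Theorem B adapts the perturbation argument for Liouville quantum gravity geodesics [MQ], with conformal maps in place of Weyl scaling. Strict monotonicity is modelled on the theorem of Bishop and Jones that wiggly sets have dimension greater than one [BJ].

## 2. Inputs and notation

**Loop soups.** Let $U$ be a Jordan domain in the sphere $\hat{\mathbb C}$ with $\infty\notin\partial U$. Let $\Xi$ be a Brownian loop soup in $U$ of intensity $c=(3\kappa-8)(6-\kappa)/(2\kappa)\in(0,1)$. The outer boundaries of its outermost clusters form a $\mathrm{CLE}_\kappa$ [SW]. The filled CLE loops are disjoint closed Jordan domains in $U$ whose diameters tend to zero. A fixed point of $U$ almost surely lies in the interior of one of them. Removing these interiors from $\overline U$ gives the carpet $X$.

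The *boundary loops* of $X$ are $\partial U$ and the CLE loops. The remaining points form the set $X^\circ$ of *buried* points, which lie on no Brownian loop. By [Wh1], $X$ is homeomorphic to the standard Sierpiński carpet, so it has the following property.

**(S)** $X$ is locally connected and $X^\circ$ is dense in it. If $V\subset X$ is relatively open and connected, then $V$ and $V\cap X^\circ$ are path-connected.

In particular, two points of a continuum in $X$ can be joined in $X$ within any neighbourhood of that continuum.

**The measure $\mathbf P$.** For each rational disc consider two domains:

- the inside of the outermost loop of $\Gamma$ that lies in the disc and surrounds its centre;
- the outside of the innermost loop that surrounds the disc.

By the Markov property and inversion invariance [KW], given either domain $U$, the adjacent carpet is a CLE carpet in $U$. Let $\mathbf P$ be a mixture, with positive weights, of the resulting countably many laws of $(U,\Xi)$.

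Rational translations and dilations preserve $\mathbf P$-null sets. Every $X(L)$ arises once with $\partial U=L$ and once with $\partial U$ equal to another of its boundary loops. So it suffices to prove almost sure statements under $\mathbf P$.

**The Miller–Tian theorems.** We use [MT, Theorems 1.3–1.6] in the following form. The metric $D=D_X$ is geodesic and induces the Euclidean topology. Lengths of paths in a fixed open set $V$ are determined by $X\cap V$. For fixed $r,z$, almost surely $D_{rX+z}(rx+z,ry+z)=r^\theta D_X(x,y)$, where $1<\theta<2$. Finally, there are constants $b_\varepsilon$ such that
$$\sup_{X\times X}|D^\varepsilon/b_\varepsilon-D|\to0\quad\text{in }\mathbf P\text{-probability}.\tag{2.1}$$

To obtain (2.1), define $b_\varepsilon$ by $\mathbf E\exp(-\sup D^\varepsilon/b_\varepsilon)=\mathbf E\exp(-\sup D)$. Every subsequential limit in [MT] is a multiple of $D$, and this normalization fixes the multiple. Scaling now gives
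$$b_{m\varepsilon}/b_\varepsilon\to m^{2-\theta}\qquad(m\in\mathbb N).\tag{2.2}$$
Also $b_\varepsilon/\varepsilon^2\to\infty$, because $|P|_\varepsilon\ge\varepsilon\operatorname{diam}P$. Note that $D^\varepsilon$ is continuous and satisfies the triangle inequality.

**Notation.** Put $B_r=B(0,r)$. Diameters are Euclidean unless stated otherwise. Let $I_r(A)$ be the set of $z\in r\mathbb Z^2$ whose closed square of side $r$, centred at $z$, meets $A$. Put $N_r(A)=\#I_r(A)$, so that $r^2N_r(A)\asymp|A|_r$.

An *animal* is a finite subset of $r\mathbb Z^2$ that is connected when diagonal neighbours are allowed. It is *large* if it lies in $B_{1/r}$ and has at least $r^{-1/2}$ points. Constants $C$ depend only on $\kappa$ and may change from line to line.

## 3. Spatial decoupling

Suppose $B_8\subset U$, and put $Y=X\cap\overline B_4$. Call a Brownian loop *inner* if it lies in $B_5$, and *outer* otherwise. Let $\omega$ consist of the inner loops and the excursions of the outer loops into $B_5$. It determines the carpet $X'$ of the inner loops in $B_5$, and the trace $T$ of the outer loops in $B_5$. Clearly $X\cap B_5\subset X'$. Let $\mathbf Q$ be the law of $\omega$ when $U=B_8$.

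The set $Y$ need not be determined by $\omega$, but the ambiguity is finite.

**Lemma 3.1.** Almost surely, $Y$ belongs to a finite list determined by $\omega$. Moreover, a path in $(X'\cap B_5)\setminus T$ that meets $X$ lies in $X$.

*Proof.* Let $F$ be the union of $\hat{\mathbb C}\setminus B_5$, the outer loops, and the filled loops of $X'$ that meet $T$. Attaching to a Peano continuum a sequence of Peano continua with diameters tending to zero gives a Peano continuum. Applying this twice shows that $F$ is one. Hence the diameters of its complementary components tend to zero [Wh2].

Every cluster of $\Xi$ either has its closure in $F$, or lies in a filled loop of $X'$ disjoint from $F$. Let $O$ be a component of $\hat{\mathbb C}\setminus F$. If a cluster of the first kind surrounds a point of $O$, it surrounds all of $O$, and $X\cap O=\emptyset$. Otherwise $X\cap O=X'\cap O$.

The set $X^\circ$ is dense in $X$, is path-connected, leaves $B_5$, and avoids $F\cap B_5$. So $Y$ is determined by $\omega$ and the set of components $O$ that meet $X^\circ\cap B_{9/2}$. Each such component has diameter at least $1/2$. This proves the first claim.

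Let $w\in(X\cap B_5)\setminus T$. Take a connected open neighbourhood $V$ of $w$ in $X'$, contained in $B_5\setminus T$. By (S), the points of $V$ buried in $X'$ form a connected dense subset of $V$. This subset avoids $F$ and meets $X^\circ$, so $V\subset X$. Thus $X$ is relatively open and closed in $(X'\cap B_5)\setminus T$. ∎

Call a Brownian loop *crossing* if it meets both $\overline B_6$ and $\partial B_7$. Its *arcs* run from the first visit to $\partial B_6$ after a visit to $\partial B_7$, until the next visit to $\partial B_7$. Let $M<\infty$ be the total number of arcs. Let $\mathcal F$ record $U$ and the whole soup except the loops in $B_7$ and the interiors of the arcs.

Let $S$ be the event that no arc contains a circuit around $\overline B_5$ in $B_7\setminus\overline B_5$. If $Y\neq\emptyset$, then $S$ occurs.

**Lemma 3.2.** For every $U\supset B_8$, the law of $\omega$ is equivalent to $\mathbf Q$. There are $a,C>0$, independent of $U$, such that for every measurable $E$,
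$$\mathbb P(\{\omega\in E\}\cap S\mid\mathcal F)\le C\,\mathbf Q(E)^a .$$

*Proof.* We use the standard decomposition of the loop measure (see [W2], and [JL, §4] for the analogous formula in space). On loops with $k$ arcs, the measure is a constant times $1/k$ times the cyclic product of the Brownian path kernels between the two circles. Hence, given $\mathcal F$, the arcs are independent Brownian motions from given points of $\partial B_6$, conditioned on their exit points from $B_7$. The loops in $B_7$ form an independent soup.

Consider the part of an arc between its first and last visits to $\overline B_5$. Changing the endpoints changes its law by a bounded factor. For the starting point this is Harnack's inequality. For the exit point it holds because the Poisson kernel of $B_7\setminus\overline B_5$ is bounded above and below on $\partial B_6\times\partial B_7$. So any two conditional laws of $\omega$ with the same $M$ agree up to a factor $C^M$.

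The hitting kernels between the two circles in $B_8$ are bounded below. The soup in $B_8$ therefore has exactly $k$ arcs with probability at least $C^{-k-1}$. Every $k$ also has positive probability in $U$. This gives the equivalence, and
$$\mathbb P(\omega\in E\mid\mathcal F)\le C^{M+1}\mathbf Q(E).$$

Each arc contains a circuit around $\overline B_5$ with conditional probability at least some $p>0$. So $\mathbb P(S\mid\mathcal F)\le(1-p)^M$. Take the geometric mean of the two bounds with weights $a$ and $1-a$, where $C^a(1-p)^{1-a}\le1$. ∎

**Local envelopes.** By Lemma 3.1, under $\mathbf P(\cdot\mid B_8\subset U)$ the conditional law of $Y$ given $\omega$ consists of finitely many atoms. For a function $f(Y)\ge0$, let $\hat f(\omega)$ be its maximum over these atoms. This is the smallest function of $\omega$ that almost surely dominates $f$.

If $\pi(\omega)>0$ is the smallest mass of an atom, then under the conditioned law
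$$\mathbb P(\hat f>t)\le\mathbb P(\pi<s)+s^{-1}\mathbb P(f>t)\qquad(s>0).$$
With Lemma 3.2, this shows that *tightness and convergence to zero in probability pass from $f$ under $\mathbf P$ to $\hat f$ under $\mathbf Q$.*

For $Z=Z(\omega)\ge0$ put
$$\|Z\|=\inf\{u>0:\mathbf Q(Z>ut)\le e^{-t}\text{ for all }t\ge1\}.$$
Note that $\|1_E\|\to0$ as $\mathbf Q(E)\to0$. Let $Z[z,r]$ be the value of $Z1_S$ for the configuration $(\Xi-z)/r$, and set it to zero if $B(z,8r)\not\subset U$. If $z,r$ are rational, $B(z,8r)\subset U$, and $X$ meets $\overline B(z,r)$, then $\hat f[z,r]$ almost surely dominates the value of $f$ for $(X-z)/r$.

**Lemma 3.3.** The following hold for a soup in any $U$, and hence under $\mathbf P$.

1. For finite $I\subset r\mathbb Z^2$ and $t\ge0$, the probability that $\sum_{z\in I}Z[z,r]>C\|Z\|(\#I+t)$ is at most $e^{-t}$.
2. Almost surely, for all large $n$ and $r=1/n$, every large animal $I$ satisfies $\sum_{z\in I}Z[z,r]\le C\|Z\|\,\#I$.

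*Proof.* Lemma 3.2 gives $\mathbb E[\exp(Z1_S/(C\|Z\|))\mid\mathcal F]\le e$. If $|z-z'|\ge15r$, then $Z[z',r]$ is measurable for the $\sigma$-field $\mathcal F$ attached to $(z,r)$. Split $I$ into $225$ classes of such separated points. Successive conditioning and Hölder's inequality give
$$\mathbb E\exp\Big(\sum_{z\in I}Z[z,r]\big/(225C\|Z\|)\Big)\le e^{\#I},$$
which proves (1). There are at most $Cr^{-4}e^{4k}$ animals of size $k$ in $B_{1/r}$. Take $t=5k$ and apply Borel–Cantelli to get (2). ∎

**Remark 3.4.** We may add to $\omega$ the loops in $B_7$ of an independent Poisson process of marked loops, and let $f$ depend on $\omega$ as well as on $Y$. The proofs and constants are unchanged.

## 4. Exponential tails

**Lemma 4.1.** Let $Z_\varepsilon(\omega)\ge0$, $0<\varepsilon\le\varepsilon_0$, be tight as $\varepsilon\to0$. Suppose $\|Z_\varepsilon\|$ is bounded on compact subsets of $(0,\varepsilon_0]$. Suppose that for each integer $m\ge100$ and all small enough $\varepsilon$,
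$$Z_\varepsilon\le\frac Cm\sum_{z\in m^{-1}\mathbb Z^2\cap B_3}Z_{m\varepsilon}[z,1/m].\tag{4.1}$$
Then $\sup_\varepsilon\|Z_\varepsilon\|<\infty$. Moreover, for every $\lambda$ there is $t_0$ such that
$$\mathbf Q(Z_\varepsilon>t)\le e^{-\lambda t}\quad\text{for all }t\ge t_0\text{ and all small }\varepsilon.\tag{4.2}$$

*Proof.* If $\|Z_{m\varepsilon}\|\le u$, then Lemma 3.3(1) gives, with $C_1$ independent of $m$,
$$\mathbf Q(Z_\varepsilon>C_1ut/m)\le e^{-t}\qquad(t\ge m^2).\tag{4.3}$$
Fix $m\ge\max(C_1,100)$. By tightness, there are $u$ and a small $\varepsilon_1$ such that $\mathbf Q(Z_\varepsilon>u)\le e^{-m^2}$ for $\varepsilon\le\varepsilon_1$. Increase $u$ so that it bounds $\|Z_\varepsilon\|$ on $[\varepsilon_1,\varepsilon_0]$. For $\varepsilon\le\varepsilon_1$, the bound $\|Z_{m\varepsilon}\|\le u$ now implies $\|Z_\varepsilon\|\le u$. Induction proves the first claim. Then (4.3) with $m$ large gives (4.2). ∎

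We apply the lemma twice. Each time it suffices to prove (4.1) with $f$ on the left and $\hat f$ on the right, because the right side is a function of $\omega$.

**Channels.** A *channel* is a component of $X\cap\overline B_2$ that meets $\overline B_1$. Every channel reaches $\partial B_2$. The number $H$ of channels is finite by local connectedness.

**Lemma 4.2.** $\|\hat H\|<\infty$.

*Proof.* Let $H_\varepsilon$ be the least number of discs of radius $\varepsilon$ whose union meets every channel. Then $H_\varepsilon\le\min(H,C\varepsilon^{-2})$ for $\varepsilon\le 1$, and $H_\varepsilon=H$ for small $\varepsilon$.

Let $1\le s\le2-3/m$. Each channel meets $\partial B_s$. It therefore contains a channel at location $z$ and scale $1/m$, for some $z\in m^{-1}\mathbb Z^2$ within $1/m$ of $\partial B_s$. So $H_\varepsilon$ is at most the sum of $\hat H_{m\varepsilon}[z,1/m]$ over this ring of points. Averaging over at least $m/10$ disjoint rings gives (4.1). Apply Lemma 4.1 and let $\varepsilon\to0$. ∎

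**Links.** Choose $\varepsilon_0<1$ so that $b_\varepsilon>4\pi\varepsilon^2$ for $\varepsilon\le\varepsilon_0$. Two points are *$\varepsilon$-linked* if they are joined by a path $P\subset X$ with $\operatorname{diam}P<1$ and $|P|_\varepsilon<b_\varepsilon$. Let $W_\varepsilon$ be the largest size of a subset of $X\cap\overline B_1$ with no two points linked. Then $X\cap\overline B_1$ is covered by at most $W_\varepsilon$ relatively open sets, each consisting of the points linked to one centre in $\overline B_1$.

**Lemma 4.3.** The variables $\hat W_\varepsilon$ satisfy the conclusions of Lemma 4.1. There is also $W_0(\omega)$, with $\|W_0\|<\infty$ and tails as in (4.2), such that $X\cap\overline B_1$ is almost surely covered by $W_0$ closed $D$-balls of radius $1$.

*Proof.* We first check tightness. Let $s$ be so small that, with high probability, $2s<\min(1,\inf_{|x-y|\ge1}D(x,y))$. If the error in (2.1) is less than $s/2$, points at $D$-distance at most $s$ are linked. So $W_\varepsilon$ is at most the $s$-packing number of $(X,D)$.

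Next, if $6r\le\varepsilon$, two points of one channel at scale $r$ are joined by a path of diameter less than $\varepsilon$, so they are linked. Lemmas 4.2 and 3.3(1) therefore bound $\|\hat W_\varepsilon\|$ on compact ranges of $\varepsilon$.

To prove (4.1), call two points adjacent if they are $m\varepsilon$-linked after magnification by $m$. This graph on $X$ is connected. Each edge is realized by a path of diameter less than $1/m$ with $|P|_\varepsilon<m^{-2}b_{m\varepsilon}$. By (2.2) and $\theta>1$, this last bound is at most $b_\varepsilon/m$ for small $\varepsilon$. Unlinked points thus have graph distance greater than $m$.

Take $W_\varepsilon$ pairwise unlinked points. From each, follow a graph geodesic for $\lfloor(m-1)/2\rfloor$ steps and keep every second vertex. This gives at least $mW_\varepsilon/4$ pairwise non-adjacent points of $\overline B_{3/2}$. Sorting them by nearest point of $m^{-1}\mathbb Z^2$ proves (4.1).

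Finally, take $\varepsilon_k\to0$ along which (2.1) holds almost surely, and put $W_0=\liminf_k\hat W_{\varepsilon_k}$. Points at $D$-distance greater than $1$ are eventually unlinked, which gives the covering. Fatou's lemma gives the tails. ∎

From (4.2) and the definition of $\|\cdot\|$ we obtain the following consequence. For every $\eta>0$ there is $p>0$ such that, for all small $\delta$,
$$\mathbf Q(E)\le p\quad\Longrightarrow\quad\|(\hat W_\delta+W_0)1_E\|\le\eta.\tag{4.4}$$

## 5. Proof of Theorem A

For $h,\eta\in(0,1/4)$ and small $\delta$, put $d=D^\delta/b_\delta$ and consider three conditions.

- **(G1)** Every path $P\subset X$ that starts in $\overline B_1$ and has diameter at least $1$ satisfies $\mathrm{len}_D(P)>4h$ and $|P|_\delta>4hb_\delta$.
- **(G2)** $|\min(D,4h)-\min(d,4h)|\le\eta h$ on $(X\cap\overline B_1)\times X$.
- **(G3)** $D(x,y)<\eta h$ whenever $x\in X\cap\overline B_1$, $y\in X$ and $|x-y|\le2\delta$.

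By locality, (G1) is determined by $Y$. So is the conjunction of all three conditions, because under (G1) the relevant paths stay in $B_2$. By (2.1), for each $\eta$ the probability that one of them fails tends to zero as $\delta\to0$ and then $h\to0$.

Put $\rho(\delta)=\delta^{\theta-2}b_\delta$.

**Proposition 5.1.** For every $\eta>0$ there is $\delta_0$ such that the following holds almost surely for each fixed $\delta<\delta_0$. Let $K\subset U\cap\mathbb C$ be compact and $s>0$. For all small $\varepsilon$, every path $P\subset X\cap K$ from $x$ to $y$ of diameter at least $s$ satisfies
$$\varepsilon^{\theta-2}|P|_\varepsilon\ge(1-\eta)\rho(\delta)D(x,y).$$
If $P$ is a geodesic, then also
$$\varepsilon^{\theta-2}D^\varepsilon(x,y)\le(1+\eta)\rho(\delta)D(x,y).$$

*Proof.* It is enough to obtain errors $C\eta$. By monotonicity in $\varepsilon$, we may take $\varepsilon=\delta/n$. Magnify by $n$. We must then show
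$$D(x,y)\le(1+C\eta)|P|_\delta/b_\delta,\qquad\text{and for geodesics}\qquad d(x,y)\le(1+C\eta)D(x,y).$$
For large $n$, Lemma 3.3(2) applies to $I_1(P)$ for all the paths in question, and $N_1(P)\to\infty$ uniformly.

*Counting squares.* Fix $h_0$, independently of $\eta$, so that the envelope of the indicator that (G1) fails for $h_0$ has small norm for all small $\delta$. By Lemma 3.3(2), this condition holds around at least half of the points of $I_1(P)$. Among them choose $N_1(P)/72$ points at mutual distance at least $6$. Near each lies a subpath to which (G1) applies, and these subpaths have disjoint $\delta$-neighbourhoods. Hence
$$N_1(P)\le C\min\{\mathrm{len}_D(P),\,|P|_\delta/b_\delta\}.\tag{5.1}$$

Call a square *bad* if one of (G1)–(G3) fails around its centre. By (4.4) and Lemma 3.3(2), we can choose $h$ and then $\delta_0$ so that
$$\Sigma:=\sum_{z\in I_1(P)\text{ bad}}(\hat W_\delta+W_0)[z,1]\le C\eta N_1(P).\tag{5.2}$$

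*Upper bound.* Let $P$ be a geodesic of length $\ell$, cut into $\lceil\ell/h\rceil$ pieces of length at most $h$. Put $g=d(x,\cdot)$. This function is continuous, and $|g(u)-g(v)|\le d(u,v)$.

If a piece meets a good square, apply (G2) at a meeting point. It shows that the values of $g$ at the ends of the piece differ by at most $(1+2\eta)h$. The other pieces lie in bad squares, so their images under $g$ are covered by $\Sigma$ intervals of length $2$. Since $g(x)<1$,
$$d(x,y)\le1+(1+2\eta)(\ell+h)+2\Sigma\le(1+C\eta)\ell$$
for large $n$, by (5.1) and (5.2).

*Lower bound.* Let $P$ be arbitrary, and put $f=D(x,\cdot)$ and $\ell=D(x,y)$. For $0\le j<\lfloor\ell/h\rfloor$, choose a subpath $P_j$ on which $f$ crosses $[jh,(j+1-\eta)h]$ without leaving it.

If $P_j$ meets no bad square, then $|P_j|_\delta\ge(1-2\eta)hb_\delta$ by (G2). By (G3), these subpaths have disjoint $\delta$-neighbourhoods. The values of $f$ on the bad squares of $I_1(P)$ are covered by $\Sigma$ intervals of length $2$. So at most $4\Sigma/h$ of the subpaths meet a bad square. Therefore
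$$|P|_\delta/b_\delta\ge(1-2\eta)(\ell-1-4\Sigma).$$
Using (5.1) and (5.2) again completes the proof. ∎

Take distinct $x,y$ such that the closed $D$-ball about $x$ of radius $D(x,y)$ lies in $U$. Any path from $x$ to $y$ can be stopped when it first reaches that distance from $x$. Both bounds of the proposition therefore apply to $D^\varepsilon(x,y)$. This gives
$$(1-\eta)\rho(\delta)\le(1+\eta)\rho(\delta')\qquad(\delta,\delta'<\delta_0).$$
Thus **$\rho(\delta)$ converges to a limit in $(0,\infty)$.** Rescale $D$, and $b_\varepsilon$ accordingly, so that the limit is $1$.

**Lemma 5.2.** Let $D$ be a geodesic metric inducing the Euclidean topology on a compact set $X\subset\mathbb C$ with more than one point. Suppose that for every $\eta>0$, all small $h$, and then all small $\varepsilon$,
$$|\varepsilon^{\theta-2}D^\varepsilon(x,y)-D(x,y)|\le\eta D(x,y)\quad\text{whenever }h\le D(x,y)\le3h.$$
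Then $\varepsilon^{\theta-2}D^\varepsilon\to D$ uniformly.

*Proof.* For the upper bound, cut a geodesic into pieces of lengths in $[h,2h]$. If $D(x,y)<h$, pass instead through a point at distance $2h$ from $x$.

For the lower bound, put $h'=(1+\eta)h$. For $0\le j<\lfloor D(x,y)/h'\rfloor$, any path from $x$ to $y$ has a subpath in $\{jh'\le D(x,\cdot)\le jh'+h\}$ whose ends are at distance $h$. These sets are $\eta h$-separated for $D$, so their $\varepsilon$-neighbourhoods are disjoint for small $\varepsilon$, uniformly in $x$. Sum over $j$ and let $h,\eta\to0$. ∎

**Proof of Theorem A(1).** Each $X(L)$ is the carpet of two domains from §2 with disjoint boundaries. It is therefore covered by the interiors of two compact sets, one in each domain. Every sufficiently small $D$-ball lies in one of them. Proposition 5.1, with paths stopped as above, verifies the hypothesis of Lemma 5.2. The bound on $\mathfrak a_\varepsilon$ follows because it is a median of $\sup D^\varepsilon_X$ for one such carpet. ∎

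**Proof of Theorem A(2).** This is a deterministic consequence of (1). Let $D_\phi$ be the claimed limit, which is a geodesic metric on $\phi(X)$. Cover $X$ by finitely many discs on whose doubles $\phi$ multiplies distances by a factor in $[(1-\eta)\lambda,(1+\eta)\lambda]$, with $\lambda$ depending on the disc. For $P$ in such a disc and $\varepsilon$ small,
$$(1-\eta)^2\lambda^2|P|_{\varepsilon/((1+\eta)\lambda)}\le|\phi(P)|_\varepsilon\le(1+\eta)^2\lambda^2|P|_{\varepsilon/((1-\eta)\lambda)}.$$

Consider points at $D_\phi$-distance in $[h,3h]$. Since $\phi$ is bi-Lipschitz near $X$, nearly optimal paths for either Minkowski problem have $|P|_\varepsilon=O(h\varepsilon^{2-\theta})$. By (1) they have $D$-diameter $O(h)$. For small $h$ they lie in one disc, together with the relevant geodesics. Both $\varepsilon^{\theta-2}D^\varepsilon_{\phi(X)}$ and $D_\phi$ then equal $(1+O(\eta))\lambda^\theta D$. Apply Lemma 5.2. ∎

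**Corollary 5.3.** Let $X$ be a $\mathrm{CLE}_\kappa$ carpet in any Jordan domain $U$. Almost surely:

1. For compact $K\subset U\cap\mathbb C$ and $s>0$, the quantity $r^\theta N_r(P)$ is bounded away from zero as $r\to0$, uniformly over paths $P\subset X\cap K$ of diameter at least $s$.
2. Some path $P\subset X\cap U$ with distinct endpoints has $N_r(P)=O(r^{-\theta})$.

*Proof.* Under $\mathbf P$, use Theorem A for (1), and apply (5.1) to a short geodesic for (2). Both statements transfer by conformal invariance, since conformal maps are locally bi-Lipschitz. ∎

## 6. Proof of Theorem B

Let $\nu$ be the intensity measure of the carpets $X(L)$, $L\in\Gamma$. Under $\nu$, the outer loop is distributed as a multiple of the SLE loop measure [ACSW, Theorem 1.1], and the carpet inside it is a CLE carpet. By conformal restriction for the loop measure [Z], a conformal map between bounded simply connected domains preserves the null sets of loops in those domains. Hence it also preserves the $\nu$-null sets of carpets in them.

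Mark $X$ with a pair $(A_1,A_2)$ in either of two ways: two distinct points, using $\mu_X\otimes\mu_X$, or two distinct boundary loops, using counting measure. Call the resulting $\sigma$-finite measure $\tilde\nu$. Since $\mu_X$ is conformally covariant [MS], conformal maps preserve $\tilde\nu$-null sets too. Below, the metric of a compact set always means its Minkowski limit.

**Lemma 6.1.** For $\tilde\nu$-almost every $(X,A_1,A_2)$, there are no two shortest paths from $A_1$ to $A_2$ that differ exactly by the two arcs of a Jordan curve.

*Proof.* Let $p$ be a polynomial and $\phi_t$ the flow of $\dot z=p(z)$. Given $R$, it is conformal on $B_R$ for $t$ in an interval about $0$. For $X\subset B_R$, Theorem A(2) shows that the distance between the marks in $\phi_t(X)$ is
$$F(t)=\min_PF_P(t),\qquad F_P(t)=\int_P|\phi_t'|^\theta\,d\mathrm{len}.$$
Since $\partial_t\log\phi_t'=p'\circ\phi_t$, we have $F_P'(t)=\theta\int_{\phi_t(P)}\operatorname{Re}p'\,d\mathrm{len}$.

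The function $\log F$ is locally Lipschitz, so $F$ is differentiable for almost every $t$. At such a time every minimizer satisfies $F_P'(t)=F'(t)$, because $F_P-F$ has a minimum there. So all shortest paths between the marks in $\phi_t(X)$ give the same integral of $\operatorname{Re}p'$.

By Fubini's theorem, for almost every fixed $t$ this holds for $\tilde\nu$-almost every marked carpet in $B_R$. Choose such a $t$ with $\phi_t(B_R)\supset B_{R-1}$ and use preservation of null sets. The same conclusion then holds for almost every marked carpet in $B_{R-1}$ itself. Let $R\to\infty$ and take $p=z^k$ and $p=iz^k$ for all $k$. Almost everywhere, all shortest paths give the same integral to every harmonic polynomial.

Suppose two of them differed by the arcs of a Jordan curve $J$. The difference of their length measures would be a nonzero signed measure on $J$ annihilating all harmonic polynomials. These are dense in $C(J)$ by Walsh's theorem, a contradiction. ∎

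Suppose two points are joined by distinct geodesics, parametrized by length. They can meet only at equal times. On a maximal interval where they differ, they therefore form a Jordan curve. Switching on that interval alone contradicts Lemma 6.1. This proves uniqueness.

For $x\ne y$, the set $\{t:e^{\theta t}D_X(x,y)\in N\}$ is Lebesgue null. The same Fubini argument with $\phi_t(z)=e^tz$ gives $\tilde\nu(D_X(x,y)\in N)=0$. The diagonal is negligible because $\mu_X$ has no atoms, by the volume bounds in [MY]. ∎

## 7. Proof of Theorem C

We regard $\theta$ as a function of the intensity $c\in(0,1)$, which is continuous and strictly increasing in $\kappa$. Soups of different intensities are coupled increasingly. Write $\theta=\theta(c)$ and $\theta'=\theta(c')$.

For $c'>c$, start with $(U,\Xi)$ under $\mathbf P$ and add an independent soup $\Xi^+$ of intensity $c'-c$. Let $X^+\subset X$ be the resulting carpet.

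### 7.1 Strict monotonicity

Suppose $B_8\subset U$. Let $O^+$ be the union of the bounded complementary components of the loops of $\Xi^+$ in $B_5$. This set is open and disjoint from $X^+$.

**Lemma 7.1.** Almost surely, every nontrivial geodesic of $X$ in $B_3$ meets $O^+$.

*Proof.* Call a geodesic *unique* if no other geodesic has the same endpoints.

*Step 1: every nontrivial geodesic $P$ has a nontrivial unique subsegment.* Otherwise there are three disjoint closed time intervals on each of which $P$ forms a Jordan curve with another geodesic. Call these curves $J_1,J_2,J_3$, in order. They are disjoint, since $f=D(P(0),\cdot)$ has disjoint ranges on them.

The curves $J_2$ and $J_3$ lie on the same side of $J_1$, and $J_1$ and $J_2$ lie on the same side of $J_3$. So the sides of $J_1$ and $J_3$ away from $J_2$ have disjoint closures in the sphere. Each contains a component of $\hat{\mathbb C}\setminus X$. Let $A_1,A_2$ be the boundary loops of two such components.

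A shortest path from $A_1$ to $A_2$ meets $J_1$ at some $u$ and later $J_3$ at some $v$. Reroute it from $u$ to $v$ along $J_1$, $P$, either arc of $J_2$, $P$ and $J_3$. Both routes have length $f(v)-f(u)\le D(u,v)$. This contradicts Lemma 6.1.

*Step 2: there are few unique geodesics.* Fix a rational disc $\Delta\subset B_4$. Let $\mathcal C$ be the family of unique geodesics that are crosscuts of $\Delta$. Two members have connected, possibly empty, intersection. Adding a $k$-th member therefore creates at most $k$ new faces. In particular, four members cut $\Delta$ into at most $11$ faces.

Almost surely no rational point lies in $X$. If the sides of members of $\mathcal C$ shattered $16$ rational points, four members would create at least $16$ faces, which is impossible. By the Sauer–Shelah lemma, $\mathcal C$ induces only $O(r^{-30})$ partitions of $r\mathbb Z^2\cap\Delta$, for $r=1/n$.

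*Step 3: all of them are blocked.* Fix two disjoint rational discs in $\Delta$, and consider the members of $\mathcal C$ that separate them. For some $a>0$ and all small $r$, there are $a/r$ grid paths in $\Delta$ between the two discs, at mutual distance at least $20r$.

Each partition specifies, on each of these paths, an edge whose ends lie on different sides. Any member inducing that partition meets all these edges. Independently, each edge is enclosed by a loop of $\Xi^+$ in its $5r$-neighbourhood with probability at least some $p>0$.

Given $X$, the probability that one of these members avoids $O^+$ is thus $O(r^{-30}(1-p)^{a/r})$, which tends to $0$. By Step 1, every nontrivial geodesic in $B_3$ contains such a crosscut for some choice of the three rational discs. ∎

An *$r$-chain* is a finite sequence in $X$ with $|x_i-x_{i+1}|\le2r$ and $D(x_i,x_{i+1})\le2r^\theta$. Its length is $\sum_iD(x_i,x_{i+1})$. Consider the event that (G1) holds together with the following condition.

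- **(G4)** Every $\delta$-chain in $X\setminus O^+$ that starts in $\overline B_1$ and has length $\ell\in[h,2h]$ has endpoints at $D$-distance at most $\ell-\delta$.

This event is determined by $Y$ and the loops of $\Xi^+$ in $B_5$. Suppose the length condition in (G1) holds but (G4) fails along a sequence $\delta\to0$. Interpolate the offending chains by geodesics. By Arzelà–Ascoli, a subsequence converges to a geodesic of length at least $h$ in $\overline B_2\setminus O^+$. This contradicts Lemma 7.1.

So we can fix $h$, and then a small $\delta=1/m$ with $2\delta^\theta\le h$, making the event as likely as we wish. By Lemma 3.3 and Remark 3.4, it then holds at half or more of the points of every large animal considered below.

By Corollary 5.3, choose a path $P\subset X^+\cap U$ from $x$ to $y\neq x$ with $N_r(P)=O(r^{-\theta'})$. Let $\ell_k$ be the infimum of the lengths of $\delta^k$-chains from $x$ to $y$ whose points lie on $P$. Put $r=\delta^k$ with $k$ large, and let $\sigma$ be any such $\delta r$-chain. Then $I_r(\sigma)$ is a large animal.

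By Lemmas 4.3 and 3.3, the points of $\sigma$ are covered by $CN_r(\sigma)$ sets of diameter at most $2r$ and $D$-diameter at most $2r^\theta$. Whenever the chain enters one of these sets, jump to its last point in that set. This produces an $r$-chain with at most $CN_r(\sigma)$ steps. Thus
$$\ell_k\le Cr^\theta N_r(\sigma)\le Cr^\theta N_r(P).\tag{7.1}$$

Next choose $N_r(\sigma)/100$ points of $I_r(\sigma)$ at which the event holds, at distance at least $6r$ from each other and from $y$. From each of their squares take a piece of $\sigma$ with length in $[hr^\theta,2hr^\theta]$. By (G1) these pieces exist and are disjoint. Replacing each by a single step gives an $r$-chain, and by (G4) each replacement saves at least $\delta r^\theta$. By (7.1),
$$\mathrm{length}(\sigma)\ge\ell_k+\delta r^\theta N_r(\sigma)/100\ge(1+\gamma)\ell_k$$
for a deterministic $\gamma>0$.

So $\ell_{k+1}\ge(1+\gamma)\ell_k$ for large $k$, and $\ell_k\ge D(x,y)>0$. But (7.1) gives $\ell_k=O(\delta^{k(\theta-\theta')})$. Hence $\theta'>\theta$. ∎

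### 7.2 Left continuity

Let $X'_c$ be the carpet at intensity $c$ in $B_5$, and $\Lambda_c(q)$ its filled loop containing a rational point $q$. Two laws depend continuously on $c$, by their explicit formulas:

- the law of the conformal radius of $\operatorname{int}\Lambda_c(q)$ seen from $q$ [SSW];
- the law of the modulus of the annulus $B_5\setminus\Lambda_c(q)$ [ARS].

Both quantities are strictly monotone under inclusion and continuous along increasing unions of domains. Ordered random variables with the same law are equal. So for fixed $c$, almost surely,
$$\bigcup_{c'<c}\operatorname{int}\Lambda_{c'}(q)=\operatorname{int}\Lambda_c(q),\qquad\bigcap_{c'>c}\Lambda_{c'}(q)=\Lambda_c(q).\tag{7.2}$$
This use of the conformal radius appears in [ACSW2, Appendix A].

Let $n_c(\delta)$ be the least number of $\delta$-squares covering a continuum in $X'_c\cap\overline B_2$ that joins $\overline B_1$ to $\partial B_2$. Set it to $\infty$ if there is no such continuum. By (7.2), $X'_{c'}\downarrow X'_c$ as $c'\uparrow c$. Compactness then gives $n_{c'}(\delta)=n_c(\delta)$ for $c'<c$ close to $c$.

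Fix a small absolute constant $p$. By Corollary 5.3 and (S), there is $h>0$ with the following property. For each small $\delta=1/m$, and all $c'<c$ close enough to $c$,
$$\mathbb P\big(n_{c'}(\delta)<h\delta^{-\theta}\big)\le p.$$

The copies of this event in disjoint discs $B(z,5r)$ are independent. A union bound over animals shows that, for small $r=\delta^k$, they occur at no more than half of the points of any large animal. Inside each such disc, the carpet of a larger domain is contained in the carpet of the disc.

Hence the path of Corollary 5.3(2), at intensity $c'$, satisfies
$$N_{\delta r}(P)\ge(h/100)\,\delta^{-\theta}N_r(P)$$
for all these $r$. Iteration gives $\theta'\ge\theta-\log(100/h)/\log(1/\delta)$. Since $\delta$ is arbitrary and $\theta(\cdot)$ is increasing, $\theta(\cdot)$ is left continuous. ∎

### 7.3 Right continuity

**Lemma 7.2.** Fix $c<1$. Almost surely, for every $\eta>0$ the following holds for all $c'>c$ close to $c$. If a path $\gamma\subset X'_c$ has its endpoints in $X'_{c'}$, they are joined by a path in $X'_{c'}\cap B_\eta(\gamma)$.

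*Proof.* Fix $c_1\in(c,1)$, and take $c'\le c_1$ throughout.

*Step 1: obstacles are thick.* In a whole-plane soup of intensity $c_1$, consider the event that, for every $t>0$, a given annulus is crossed by a path covered by finitely many loops of diameter less than $t$. This is a tail event, and its probability depends only on the ratio of the radii.

The probability cannot be $1$ for all ratios. Indeed, filled CLE loops above any given size avoid a neighbourhood of a buried point, so some rational annulus in $B_5$ is crossed by no cluster of the soup in $B_5$. The probability is therefore $0$ for some ratio.

Cover $\overline B_5$ by the inner discs of finitely many small annuli with this ratio. We get a random $t>0$ such that, whenever finitely many loops cover a path of diameter at least $\eta$, one of them meets the path and has diameter at least $t$.

Only finitely many loops in $B_5$ are that large. Divide each into finitely many pieces of diameter at most $\eta$. Every nontrivial piece of a Brownian loop encloses a disc. So there is $s>0$ with the following property.

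**(T)** If finitely many loops in $B_5$ cover a path of diameter at least $\eta$, one of them has a piece of diameter at most $\eta$ that meets the path and encloses a disc of radius $s$.

In particular, every filled $c'$-loop of diameter greater than $\eta$ is $\Lambda_{c'}(q)$ for some $q$ in a finite set that does not depend on $c'$. As $\eta$ is arbitrary, (7.2) shows that $X'_{c'}\to X'_c$ in Hausdorff distance as $c'\downarrow c$.

*Step 2: short crosscuts cut off short arcs.* Fix one of these points $q$. We claim that for some $\eta'\in(0,\eta)$ and all $c'$ close to $c$, every crosscut of $\operatorname{int}\Lambda_{c'}(q)$ of diameter at most $\eta'$ cuts off a boundary arc of diameter at most $10\eta$.

Otherwise there are $c_n\downarrow c$ and crosscuts $\chi_n$ shrinking to a point $w\notin\operatorname{int}\Lambda_c(q)$, with both arcs of diameter greater than $10\eta$. The cluster bounded by $\partial\Lambda_{c_n}(q)$ is connected and accumulates at every boundary point. On each side of $\chi_n$ it therefore contains a path of diameter at least $\eta$ outside $B(w,3\eta)$, covered by finitely many loops.

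By (T), each side contains a disc of radius $s$. Along a subsequence these converge to discs in $\Lambda_c(q)$, by (7.2). Their centres are joined by a path in $\operatorname{int}\Lambda_c(q)$. For large $n$ this path avoids $\chi_n$ but joins its two sides, a contradiction.

*Step 3: shadowing.* Take two points of $X'_{c'}$ within $\eta'$ of each other. In the segment between them, replace each crosscut of a filled loop by a boundary arc of diameter at most $10\eta$. The closure of the result is a continuum in $X'_{c'}$. By (S), the points are joined in $X'_{c'}$ by a path of diameter at most $25\eta$.

Now choose successive points along $\gamma$ at spacing at most $\eta'/3$. By Step 1, each can be moved into $X'_{c'}$ by at most $\eta'/3$, keeping the endpoints fixed. Join consecutive points as above. This proves the lemma with $26\eta$ in place of $\eta$. ∎

Return to the setting of §3, and add to $\omega$ the extra loops in $B_7$ as in Remark 3.4. For fixed small $\delta$, let $G_{c'}$ be the event that both of the following hold.

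- **(a)** No loop of $\Xi^+$ in $B_7$ meets both $\overline B_4$ and $\partial B_5$.
- **(b)** Let $\gamma$ be a path in $Y\cap\overline B_2$. Let $\alpha,\beta$ be paths in $Y\cap X'_{c'}$ of diameter $\delta$ that meet $\gamma$. Then $\alpha$ is joined to $\beta$ by a path in $(X'_{c'}\setminus T)\cap B_{3\delta}(\gamma)$.

This event is determined by $(Y,\omega)$.

**Lemma 7.3.** The probability of $G_{c'}$ tends to $1$ as $c'\downarrow c$.

*Proof.* Condition (a) concerns a set of loops of finite mass, so its probability tends to $1$.

The set $Y\cap T$ lies in the outer boundaries of finitely many outer loops. These boundaries are Jordan curves [W1], independent of $X'_c$. A fixed point of $B_5$ is almost surely outside $X'_c$, so $Y$ contains no arc of any of them. Hence $Y\cap T$ is totally disconnected. By compactness, there is $s>0$ such that every continuum in $Y$ of diameter $\delta$ has a point at distance at least $s$ from $T$.

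Cover $X\cap\overline B_3$ by finitely many connected open subsets of $X$ of diameter less than $\min(s,\delta)/4$. Choose a buried point in each. Whenever two sets intersect, join their points by a buried path in their union, using (S). These finitely many paths stay at distance at least some $s'\in(0,s/2)$ from $T$.

Given $\alpha,\beta,\gamma$, choose points of $\alpha$ and $\beta$ at distance at least $s$ from $T$. Following the cover along $\alpha$, $\gamma$ and $\beta$ joins them by a path in $X\cap B_{2\delta}(\gamma)$ at distance at least $s'$ from $T$. Apply Lemma 7.2 with $\eta=\min(s'/2,\delta)$, which does not depend on $\alpha,\beta,\gamma$. ∎

We must also allow for large loops of $\Xi^+$. Let $\Xi^*$ consist of $\Xi$ and the crossing loops of $\Xi^+$, and let $X^*\supset X^+$ be its carpet. Crossing loops have finite mass, so the law of $(U,\Xi^*)$ is absolutely continuous with respect to $\mathbf P$. The envelope bounds therefore hold almost surely for $\Xi^*$.

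Given everything outside, the local datum of $\Xi^*$ is built from $M$ independent arcs, a soup of intensity $c$ in $B_7$, and the independent extra loops in $B_7$. The bounds in Lemmas 3.2 and 3.3 use only this description. They thus hold for variables evaluated on $\Xi^*$, defined separately at each $(z,r)$, with constants independent of $c'$.

Suppose $G_{c'}$ holds for $\Xi^*$. By (a), its trace $T$ agrees in $\overline B_4$ with that of $\Xi\cup\Xi^+$. Take two points of $X^+$ joined by a path $\gamma\subset X^*\cap\overline B_2$. Apply (b) to paths $\alpha,\beta\subset X^+$ starting at these points. By Lemma 3.1 at intensity $c'$, the connecting path lies in $X^+$. So the points are joined in $X^+\cap B_{3\delta}(\gamma)$.

In particular, two points of $X^+$ that are $\delta$-linked in $X^*$ to the same centre in $\overline B_1$ are joined in $X^+$ by a path with
$$N_\delta\le C\delta^{-2}b_\delta\le C\delta^{-\theta}.\tag{7.3}$$

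Fix a small $\delta=1/m$. By Lemma 7.3, for $c'$ close to $c$ the envelope of $1_{G_{c'}^c}$ has norm at most $\delta^{2-\theta}$. Let $P\subset X^+$ join fixed distinct points within a compact subset of $U$, and let $r=\delta^k$ be small. Call $z\in I_r(P)$ good if $G_{c'}$ holds for $\Xi^*$ at $(z,r)$, and bad otherwise.

Cover $P$ by the discs $B(z,r)$ for bad $z$, and by at most $\hat W_\delta[z,r]$ open sets of linked points for each good $z$. Subdivide $P$ into finitely many pieces, each lying in one member of the cover. Keep the pieces assigned to bad discs. On reaching a piece assigned to a linked set, use (7.3) to go directly to the end of the last piece assigned to that set.

Each linked set is used at most once. We obtain a path $P'\subset X^+\cap B_{4r}(P)$ with the same endpoints. By Lemma 3.3,
$$N_{\delta r}(P')\le C\delta^{-\theta}\sum_{z\in I_r(P)}\hat W_\delta[z,r]+C\delta^{-2}\,\#\{\text{bad }z\}\le C_2\,\delta^{-\theta}N_r(P),$$
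where $C_2$ depends on neither $\delta$ nor $c'$.

Start at a small scale and iterate. All the paths stay in one compact subset of $U$. Corollary 5.3(1) at intensity $c'$ gives
$$\theta'\le\theta+\log C_2/\log(1/\delta).$$
Since $\delta$ is arbitrary, $\theta(\cdot)$ is right continuous. ∎

### 7.4 The limit as $\kappa\downarrow8/3$

As in [SW], we compare with fractal percolation. Take the soup in $U=(0,1)\times(-1,2)$, and fix $m\ge3$. For $k\ge1$, discard a closed $m$-adic subsquare of $[0,1]^2$ of side $m^{-k}$ if it meets a loop with diameter in $(m^{-k},m^{-k+1}]$. Discard the unit square if it meets a loop of diameter greater than $1$.

The levels are independent. Within a level, the range of dependence is bounded in terms of $m$, and each square is discarded with probability $O_m(c)$. By [LSS], the retained squares dominate a fractal percolation whose retention probability tends to $1$ as $c\to0$. By [CCD], for small $c$ there is, with positive probability, an infinite tree of retained squares in which each square has at least $m^2-1$ children.

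Within one square of this tree, any two children are joined by a side-adjacent chain of at most $3m$ children. Adjacent squares have adjacent children. Successive refinement therefore gives nested left-to-right chains with at most $(3m)^k$ squares at level $k$. They converge to a path $P$ that avoids every loop and has $N_{m^{-k}}(P)=O((3m)^k)$.

This path contains a simple crosscut of $U$. Each cluster lies on one side of the crosscut, so the crosscut lies in the carpet. Corollary 5.3(1) gives
$$\theta\le\frac{\log(3m)}{\log m}$$
for all small $c$. Let $m\to\infty$ and recall that $\theta>1$. This completes the proof of Theorem C. ∎
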